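# Ramanujan duals with multiplicities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Burger, Li and Sarnak showed that induction, restriction and tensor products respect automorphic duals. We show that these operations also respect multiplicity per unit volume, uniformly in the level and for every rational subgroup. For groups of type $F_4$ we gain a further power of the level. In particular, the eighth Betti number of the principal congruence covers of any compact quotient of $F_{4(4)}$ grows at least like $\mathrm{vol}^{17/52}$.

Let $G\subset \mathrm{GL}_n$ be a connected semisimple group over $\mathbb Q$. For a $\mathbb Q$-subgroup $H$ put $\Gamma_H=H(\mathbb Z)$, let $\Gamma_H(N)$ be its principal congruence subgroup of level $N$, and let $i_H(N)$ be the index. We drop the subscript on $\Gamma$ when $H=G$. The automorphic dual $\widehat H_{\rm Aut}$ of [BLS] is the closure of the union of the spectra of the spaces $L^2(\Gamma_H(N)\backslash H(\mathbb R))$. These are formed with right Haar measure, and $R$ denotes the right regular action.

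The main theorem of [BLS] (see also [BS], and [CU] for finite places) says that automorphic duals are stable under induction, under restriction to semisimple subgroups, and under tensor products. It does not say how often a representation occurs, and that is the question studied here. Since there may be continuous spectrum, we first need a way of counting.

By a *test measure* on $H(\mathbb R)$ we mean a smooth compactly supported measure $f$ with $f^*=f$. For a vector $v$ in a unitary representation $\tau$ put
$$Q_f(v)=\langle\tau(f)v,v\rangle-\|v\|^2 .$$
Let $U_f$ be the set of irreducible representations on which $Q_f$ takes a positive value. Then $Q_f$ takes a positive value on $\tau$ exactly when $\tau$ weakly contains a member of $U_f$.

The sets $U_f$ form a basis of the Fell topology. Indeed, given a neighbourhood of $\pi$, some element of the group $C^*$-algebra has norm $2$ at $\pi$ and vanishes off that neighbourhood. Approximate it by a smooth compactly supported $b$ and take $f=b^**b$.

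**Definition.** Let $\Omega\subset\Gamma_H\backslash H(\mathbb R)$ be compact. A function on $\Gamma_H(N)\backslash H(\mathbb R)$ *lies over* $\Omega$ if it vanishes off the preimage of $\Omega$. Let $\mathcal N_H(f,\Omega,N)$ be the largest dimension of a space of $L^2$ functions lying over $\Omega$ on which $Q_f$ is positive definite. The *density* is
$$d_H(f,\Omega,N)=\mathcal N_H(f,\Omega,N)/i_H(N).$$

Thus $\pi\in\widehat H_{\rm Aut}$ if and only if, for each $U_f\ni\pi$, some $d_H(f,\Omega,N)$ is positive.

Write $\operatorname{mult}(U,\Gamma)$ for the total multiplicity of the members of $U$ as subrepresentations of $L^2(\Gamma\backslash G(\mathbb R))$. If the quotient is compact and $\Omega$ is all of it, then
$$\operatorname{mult}(U_f,\Gamma(N))\le \mathcal N_G(f,\Omega,N)\le C_f\operatorname{mult}(U_f,\Gamma(N)),\tag{1}$$
because the Hilbert–Schmidt norm of $\pi(f)$ is bounded on the unitary dual. The same holds for any cocompact lattice in a real reductive group. The second inequality also holds without compactness when $U_f$ is a single isolated point.

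**Theorem 1.** *Let $H$ be any $\mathbb Q$-subgroup of $G$. Let $\pi,\pi_1,\pi_2$ be irreducible unitary representations of $G(\mathbb R)$, and let $\sigma$ be one of $H(\mathbb R)$.*

(i) *Suppose that $\operatorname{Ind}\sigma$ weakly contains $\pi$, and let $\pi\in U_f$. There is $U_h\ni\sigma$ such that for every $\Omega$ there are $\Omega'$ and $c>0$ with*
$$d_G(f,\Omega',N)\ge c\,d_H(h,\Omega,N)\quad\text{for all sufficiently large }N.$$

(ii) *Suppose that $\operatorname{Res}\pi$ weakly contains $\sigma$, and let $\sigma\in U_h$. There is $U_f\ni\pi$ such that for every $\Omega$ there are $\Omega'$, $c>0$ and $\ell\in\mathbb N$ with*
$$d_H(h,\Omega',\ell N)\ge c\,d_G(f,\Omega,N)\quad\text{for all }N.$$

(iii) *Suppose that $\pi_1\otimes\pi_2$ weakly contains $\pi$, and let $\pi\in U_f$. There are $U_{f_i}\ni\pi_i$ such that for every $\Omega$ there are $\Omega'$, $c>0$ and $\ell\in\mathbb N$ with*
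$$d_G(f,\Omega',\ell N)\ge c\,d_G(f_1,\Omega,N)\,d_G(f_2,\Omega,N)\quad\text{for all }N.$$

Retaining only the positivity of the densities gives Theorem 1 of [BLS], now without the assumption that $H$ is semisimple in (ii). For anisotropic $G$, (1) turns each part into an inequality between ordinary multiplicities divided by volumes. We give three examples.

**Example A.** The trivial representation is weakly contained in $L^2(\Gamma_H\backslash H(\mathbb R))$. Indeed, by the theorem of Borel and Harish-Chandra, $\Gamma_H$ is, up to finite index, a lattice in a normal subgroup with amenable quotient. So (i) applies with $\sigma=\mathbf 1$. Whenever $U_f$ meets the spectrum of $L^2(H(\mathbb R)\backslash G(\mathbb R))$, it gives
$$\mathcal N_G(f,\Omega',N)\gg i_G(N)/i_H(N)\qquad(N\text{ large}).\tag{2}$$
An isolated point of that spectrum, shown in [BLS] to occur at some level, therefore has multiplicity $\gg i_G(N)/i_H(N)$ at every large level.

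For $H=\{e\}$ this is the order of growth found by de George and Wallach [GW], and it cannot be improved. Translates of a cycle have been counted in special cases by Xue [X] and by Studenmund and Tshishiku [ST]. Tsuzuki's limit formulas for periods on unitary groups [T] are also close to (2).

**Example B.** Let $G$ be the restriction of scalars of a spin group over a totally real field other than $\mathbb Q$. Suppose that its only noncompact factor is $\mathrm{Spin}(n,1)$, with $n\ge4$, and let $H$ be a vector stabilizer with noncompact factor $\mathrm{Spin}(n-1,1)$. Parametrize spherical representations as in [BLS], so that $\rho=(n-1)/2$.

By (2), at every large level there are $\gg\mathrm{vol}^{2/(n+1)}$ parameters in any fixed neighbourhood of $\rho-1$. For $s>\frac12$ the restriction of $\pi_s$ weakly contains $\pi_{s-1/2}$ [BS]. So (ii) bounds the density near $s$ on $G$ by the density near $s-\frac12$ on $H$.

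For cohomological theta lifts from $\mathrm{SL}_2$, with $n$ odd, Cossutta and Marshall [CM] obtain the exact exponent $2/n$ in suitable $p$-power towers. This is one power of the norm of the level more than (2) gives. The next example gains that power for an exceptional group.

**Example C.** Let $J$ be an Albert algebra over a number field $k$, and let $G=\operatorname{Aut}J$, a $k$-group of type $F_4$. Assume that $G$ is compact at some real place and that $G_\infty=G(k\otimes\mathbb R)$ is not compact. Let $X$ be the variety of primitive idempotents of $J$. It is a form of $F_4/\mathrm{Spin}_9$ and has dimension $16$.

The algebra $J$ splits at every finite place. Fix a lattice $\Lambda\subset J$ each of whose completions is the algebra of Hermitian $3\times3$ matrices over the split integral octonions. For an ideal $\mathfrak n$, let $\Gamma(\mathfrak n)$ be the group of automorphisms of $\Lambda$ acting trivially on $\Lambda/\mathfrak n\Lambda$. Its covolume is $\asymp(\mathrm N\mathfrak n)^{52}$. Here (2) gives the exponent $16$, but more is true.

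**Theorem 2.** *Let $U$ be an open subset of $\widehat G_\infty$ that meets the spectrum of $L^2(X(k\otimes\mathbb R))$. For all ideals $\mathfrak n$ of sufficiently large norm,*
$$\operatorname{mult}(U,\Gamma(\mathfrak n))\gg(\mathrm N\mathfrak n)^{17}.$$

This applies, for instance, to any neighbourhood of the spherical representation of $F_{4(-20)}$ with parameter $3$ found in [BLS, Example C].

Now let $\Gamma$ be a cocompact lattice in $F_{4(4)}$. By Margulis's theorem, a conjugate of $\Gamma$ is commensurable with a group $\Gamma(1)$ as above, with $k$ totally real and $G$ compact at the other real places. Here $k\ne\mathbb Q$, since a $\mathbb Q$-form of $F_4$ that splits over $\mathbb R$ is split.

As shown in [BLS] from results of Oshima–Matsuki and Vogan, $L^2(F_{4(4)}/\mathrm{Spin}(5,4))$ contains an isolated representation with cohomology in degrees $8$ and $20$. Theorem 2 and Matsushima's formula therefore give the following. The corresponding result of [BLS] is that these Betti numbers are unbounded.

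**Corollary.** *For every cocompact lattice $\Gamma$ in $F_{4(4)}$ and all $\mathfrak n$ of large norm, the group $\Gamma_{\mathfrak n}=\Gamma\cap\Gamma(\mathfrak n)$ satisfies*
$$b_8(\Gamma_{\mathfrak n})=b_{20}(\Gamma_{\mathfrak n})\gg(\mathrm N\mathfrak n)^{17}\asymp[\Gamma:\Gamma_{\mathfrak n}]^{17/52}.$$

The usual lower bound for multiplicities is the least dimension of a new representation of the deck group [SX]. For $F_4$ it has exponent $8/52$. This is the exponent recently obtained by Liu, McReynolds and Wen [LMW] for $b_4$ of lattices in $F_{4(-20)}$.

We expect $17$ to be the exact exponent. The representations in question should be lifts from $\mathrm{PGL}_2$; see [KS] for the local lift and [Sh] for the global lift to the compact form over $\mathbb Q$. Heuristically, about $(\mathrm N\mathfrak n)^2$ lifts occur, each with about $(\mathrm N\mathfrak n)^{15}$ fixed vectors. We have not proved a matching upper bound, and we do not know the best exponent for a general pair $H<G$.

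We turn to the proofs. Theorem 1 combines a trace estimate with the two devices of [BLS] and [BS]: approximation of $\Gamma_H$ by congruence subgroups, and equidistribution of Hecke points. Theorem 2 uses many Hecke translates of the $\mathrm{Spin}_9$-orbits at once. Their inner products are computed by Poisson summation in the manner of Weil [W]. Related Fourier transforms appear in Sakellaridis's work on rank one varieties [Sa].

**Proof of Theorem 1.** We use the following remark twice. Let $A$ map a finite-dimensional Hilbert space, with orthonormal basis $(e_j)$, into a unitary representation. Then $Q_f$ is positive definite on a subspace of the image of dimension at least
$$\|f\|^{-1}\|A\|^{-2}\sum_jQ_f(Ae_j),\tag{3}$$
where $\|f\|$ is the total variation. Indeed, the sum is the trace of the form $Q_f\circ A$, whose eigenvalues are at most $\|f\|\|A\|^2$.

*Part* (i). Let $d_0y$ be the geometric mean of left and right Haar measure on $H(\mathbb R)$. For $v$ in a unitary representation $\tau$ of $H(\mathbb R)$ and $\phi\in C_c^\infty(G(\mathbb R))$, define a vector of $\operatorname{Ind}\tau$ by
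$$(v*\phi)(g)=\int\phi(y^{-1}g)\,\tau(y)v\,d_0y .$$
Unfolding gives
$$\langle v*\phi_1,v*\phi_2\rangle=\int\kappa(y)\langle\tau(y)v,v\rangle\,d_0y,\qquad\kappa(y)=\int\phi_1(y^{-1}g)\overline{\phi_2(g)}\,dg .$$
Hence $Q_f(v*\phi)=\langle\tau(h)v,v\rangle$ for a test measure $h$ depending only on $f$ and $\phi$.

Fix a unit vector $v$ of $\sigma$. By irreducibility the vectors $v*\phi$ are dense in $\operatorname{Ind}\sigma$, so we may choose $\phi$ with $Q_f(v*\phi)>1$. Then $\sigma\in U_h$.

Let $W$ be a space realizing $\mathcal N_H(h,\Omega,N)$. By induction in stages, each $w*\phi$ with $w\in W$ is a function on $\Gamma_H(N)\backslash G(\mathbb R)$, and $Q_f(w*\phi)\ge\|w\|^2$. This function and its image under $R(f)$ are supported in $\Gamma_HS$, where $S$ is a compact set independent of $N$.

For large $N$ the set $\Gamma_H(N)\backslash\Gamma_HS$ injects into $\Gamma(N)\backslash G(\mathbb R)$. To see this, suppose that $\gamma\eta s=\eta's'$ with $\gamma\in\Gamma(N)$, $\eta,\eta'\in\Gamma_H$ and $s,s'\in S$. Then $\eta'^{-1}\gamma\eta$ lies in the finite set $\Gamma\cap SS^{-1}$ and satisfies the integral equations of $H$ modulo $N$. For large $N$ it therefore lies in $H$, and so does $\gamma$.

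We may thus regard $w*\phi$ as a function on $\Gamma(N)\backslash G(\mathbb R)$ without changing $Q_f$. Take one copy of $W$ for each of the $i_G(N)/i_H(N)$ cosets $\gamma\Gamma(N)\Gamma_H$ in $\Gamma$. Let $A$ send $w$ in that copy to the translate of $w*\phi$ by $\gamma$.

These translates lie over the image $\Omega'$ of $S$. No point belongs to more than $|\Gamma\cap SS^{-1}|$ of the sets $\gamma\Gamma(N)\Gamma_HS$, so $\|A\|$ is bounded independently of $N$. The sum in (3) is at least $\dim W\cdot i_G(N)/i_H(N)$, which proves (i).

*Part* (ii). Give $\Gamma\backslash G(\mathbb R)$ mass one. By a *Hecke average* we mean a convex combination of products of normalized Hecke operators. It has the form $TF(g)=\sum_\delta c_\delta F(\delta g)$, a finite convex combination with $\delta\in G(\mathbb Q)$.

Given finitely many $F\in C_c(\Gamma\backslash G(\mathbb R))$, a single $T$ makes each $TF$ uniformly close to $\int F$ on a given compact set (cf. [BS]). Here is a proof. The element of least $L^2$ norm in the closure of the convex set of tuples $(TF)$ is fixed by all Hecke operators. By strict convexity it is left invariant under the dense subgroup $G(\mathbb Q)$, so it is constant. The functions $TF$ are equicontinuous, so $L^2$ convergence implies locally uniform convergence.

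Fix any unit vector $v$ of $\pi$. Choose $b\in C_c^\infty(G(\mathbb R))$ with $Q_h(\pi(b)v)>1$, and put
$$f=b^**h*b-b^**b .$$
Then $Q_f(v)>0$. Let $w_1,\dots,w_p$ be orthonormal functions of level $N$, lying over $\Omega$, with $Q_f(w_j)>0$ for each $j$. We shall show that
$$d_H(h,\Omega',\ell N)\ge c\,p/i_G(N),\tag{4}$$
which implies (ii).

For $w$ lying over $\Omega$ and all $g$,
$$\sum_{\gamma\in\Gamma(N)\backslash\Gamma}|R(b)w(\gamma g)|^2\le C\|w\|^2\tag{5}$$
with $C$ independent of $N$. Indeed, the left side vanishes unless $\Gamma g$ lies in a fixed compact set. There the sets $\gamma g\operatorname{supp}b$ have bounded overlap, and Cauchy–Schwarz applies. The same bound holds for derivatives of $b$.

Put $u_j=R(b)w_j$, so that $Q_h(u_j)>1$, and define
$$K(g,x)=\frac1p\sum_j\sum_{\gamma\in\Gamma(N)\backslash\Gamma}u_j(\gamma gx)\overline{u_j(\gamma g)},\qquad F(g)=\int K(g,x)\,dh(x)-K(g,e).$$
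Then $|K|\le C$, the function $F$ is left $\Gamma$-invariant, and $\int F\ge1$. By (5) and the Arzelà–Ascoli theorem, all the functions $F$ arising in this way, for all $N$, have support in one compact set and form a precompact family in the uniform norm.

By the first sentence of Example A, there is a real unit vector $\chi\in C_c(\Gamma_H\backslash H(\mathbb R))$ with
$$C\|h\|\,\|R(x)\chi-\chi\|\le\tfrac14\qquad(x\in\operatorname{supp}h).$$
Let $\Omega'=\operatorname{supp}\chi$. Choose one Hecke average $T$ such that $\operatorname{Re}TF\ge\frac34$ on the image of $\Omega'$ for every $F$ in the family. Let $\ell$ be the square of a common denominator of the matrices $\delta^{\pm1}$ occurring in $T$. Then $\delta\Gamma(\ell N)\delta^{-1}\subset\Gamma(N)$.

For $\gamma\in\Gamma(N)\backslash\Gamma$ and $w$ in the span of the $w_j$, set
$$A_{\delta,\gamma}w(y)=\chi(y)\,R(b)w(\gamma\delta y),\qquad y\in\Gamma_H(\ell N)\backslash H(\mathbb R).$$
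Conjugation by $\delta$ maps $\Gamma_H(\ell)/\Gamma_H(\ell N)$ to $\Gamma/\Gamma(N)$ with kernel of order at most $\ell^{2n^2}$. So (5) gives $\|A_{\delta,\gamma}\|^2\le C\ell^{2n^2}i_H(\ell)$. Moreover,
$$\frac1p\sum_{\delta,\gamma,j}c_\delta Q_h(A_{\delta,\gamma}w_j)=\sum_\delta c_\delta\int\Big(\int\chi(yx)\chi(y)K(\delta y,x)\,dh(x)-\chi(y)^2K(\delta y,e)\Big)dy .$$
Replacing $\chi(yx)$ by $\chi(y)$ costs at most $\frac14i_H(\ell N)$ and leaves $\int\chi^2\,TF$. The expression is therefore at least $\frac12i_H(\ell N)$. For some $\delta$ and $\gamma$ it follows that
$$\sum_jQ_h(A_{\delta,\gamma}w_j)\ge\frac{p\,i_H(\ell N)}{2\,i_G(N)},$$
and (3) gives (4).

*Part* (iii). Apply the preceding argument to the diagonal subgroup of $G\times G$ and a unit vector $v_1\otimes v_2$ of $\pi_1\boxtimes\pi_2$. It produces a test measure $f'$ on the product, with $Q_{f'}(v_1\otimes v_2)>0$, for which (4) holds.

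The coefficient of $v_i$ is an extreme point of the weak* compact convex set of positive definite functions bounded by $1$. By Choquet's lemma, the open half-spaces containing it cut out a neighbourhood basis. On functions of norm one, the weak* topology is that of locally uniform convergence [D, 13.5.2].

Hence there is a test measure $f_i$ with $Q_{f_i}(v_i)>0$ and the following property: every unit vector $w_i$ with $Q_{f_i}(w_i)>0$, in any unitary representation, has coefficient within a prescribed distance of that of $v_i$ on a prescribed compact set. Choose these so that $Q_{f'}(w_1\otimes w_2)>0$. Now apply (4) to the products of orthonormal bases of spaces realizing $\mathcal N_G(f_1,\Omega,N)$ and $\mathcal N_G(f_2,\Omega,N)$. ∎

**Local estimates for Theorem 2.** Write $\operatorname{tr}$, $(\ ,\ )$, $\det$ and $\#$ for the trace, trace form, cubic norm and adjoint of $J$. Then $X=\{x:x^\#=0,\ \operatorname{tr}x=1\}$. Let $Z\subset X^2$ be the variety of orthogonal pairs of idempotents. For $t\ne0,1$ let $V_t\subset X^2$ be defined by $(x,y)=t$. We use the following standard facts.

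* The varieties $X$ and $Z$ have $k$-points. Over $\bar k$, the group $G$ is transitive on $X$, $Z$ and $V_t$, with stabilizers $\mathrm{Spin}_9$, $\mathrm{Spin}_8$ and $\mathrm{Spin}_7$. The fibre of $V_t$ over $x$ is the quadric of vectors of norm $t(1-t)$ in the $16$-dimensional Peirce space of $x$. See [SV], [I].
* A simply connected semisimple group $S$ has Tamagawa number $1$. The set $H^1(k_v,S)$ is trivial for finite $v$, and $H^1(k,S)\to\prod_{v\mid\infty}H^1(k_v,S)$ is bijective. See [Ko], [PR].

Let $F$ be a non-archimedean completion of $k$, with integers $\mathcal O$, uniformizer $\varpi$ and residue field $\mathbb F_q$. Let $\psi$ be a character of conductor $\mathcal O$. Put $|a|_+=\max(1,|a|)$, and write $A\lesssim B$ for $A\le(1+O(q^{-3}))B$ with an absolute constant. Such estimates can be multiplied over all places. Unmarked congruences are modulo $\varpi$.

Let $\Lambda$ now denote the Hermitian matrices over the split octonions $\mathbb O$ over $\mathcal O$, with diagonal idempotents $e_i$. Let $\|\cdot\|$ be the norm with unit ball $\Lambda$. The octonion norm $n(\cdot)$ is a hyperbolic form of rank $8$, with bilinear form $n(\cdot,\cdot)$. Write $z^\flat$ for the lower right $2\times2$ block of $z$.

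Let $\mathcal M$ be the group of linear automorphisms of $\Lambda$ that multiply $\det$ by a unit. It is closed under transposition and preserves $\|y\|$ and $\|y^\#\|$. It contains unit scalars, permutations of the indices, and the elementary operations. The operation adding $a$ times row $2$ to row $1$, and likewise for columns, fixes $z^\flat$ and acts by
$$z_{11}\mapsto z_{11}+n(a,z_{12})+n(a)z_{22},\qquad z_{12}\mapsto z_{12}+az_{22},\qquad z_{13}\mapsto z_{13}+az_{23}.\tag{6}$$
These operations diagonalize any matrix: bring an entry of maximal size to the diagonal, clear its row, and repeat.

In particular, $\mathcal M$ is transitive on the cone
$$\mathcal C=\{z:\|z\|=1,\ z^\#=0\}.$$
This cone is smooth over $\mathcal O$ of dimension $17$, and has $(q^{12}-1)(q^9-1)/(q^4-1)$ points modulo $\varpi$. Where $z_{ii}$ is a unit, row $i$ gives coordinates and $z_{jj}=n(z_{ij})/z_{ii}$. The conormal vectors at $e_1$ are the matrices with zero first row. Hence, over $F$ or modulo $\varpi$,
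$$y\text{ conormal at }z\quad\Longrightarrow\quad\det y=0\ \text{ and }\ y^\#\text{ is a multiple of }z.\tag{7}$$
Let $\mu$ be the invariant probability measure on $\mathcal C$, and put $\hat\mu(y)=\int\psi((y,z))\,d\mu(z)$.

**Lemma 1.** $|\hat\mu(y)|\le\max(1,\|y\|,\|y^\#\|)^{-4}$.

*Proof.* We may take $y=\operatorname{diag}(y_1,y_2,y_3)$ with $|y_1|\ge|y_2|\ge|y_3|$ and $|y_1|>1$. The claimed bound is then $|y_1|^{-4}|y_2|_+^{-4}$. Divide $\mathcal C$ into the set $A_1$ where $z^\flat\not\equiv0$, the set $A_3$ where $z\equiv z_{11}e_1$, and the remainder $A_2$.

On $A_1$, average over the operations adding multiples of rows $2$ and $3$ to row $1$. To compute this average we may assume that $z_{22}$ is a unit. Then $z_{11}=n(z_{12})/z_{22}$ with $z_{12}$ uniformly distributed, so $\psi(y_1z_{11})$ averages to $|y_1|^{-4}$.

On $A_2$, the same averaging makes $z_{11}$ uniformly distributed, by (6). So $A_2$ contributes zero.

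On $A_3$, averaging over scalars gives $-1/(q-1)$ if $|y_1|=q$, and zero otherwise. Now $A_3$ consists of $q-1$ residue classes. The set $A_2$ contains at least $q^8$ classes: take $z_{11}$ arbitrary, $z_{12}$ one of the $(q^4-1)(q^3+1)$ nonzero null vectors, and the remaining entries zero. So $A_3$ contributes at most $|y_1|^{-8}\mu(A_2)$ in modulus.

It remains to show that
$$\Big|\int_{A_1}\psi(y_2z_{22}+y_3z_{33})\,d\mu\Big|\le|y_2|_+^{-4}\mu(A_1).$$
On $A_1$ the block $z^\flat$ is uniformly distributed among primitive blocks of determinant zero. For $|y_2|>1$, divide these blocks into those with $z_{33}\not\equiv0$, those with $z^\flat\equiv z_{22}e_2$, and the remainder. The same three computations give the bound. ∎

For $m\in\{1,\varpi\}$ let $\mathcal C_m$ be the part of $\mathcal C$ where the trace is $m$. By (7), the trace is a submersion on $\mathcal C$ modulo $\varpi$. Let $\mu_m$ be the fibre measure of $\mu$ on $\mathcal C_m$, and let $\nu_m$ be the proportional probability measure.

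**Lemma 2.** *The mass of $\mu_m$ differs from $1$ by at most $1/(q^7-1)$. For $z'\in\mathcal C$ and $\xi\in F$,*
$$\Big|\int\psi(\xi(z,z'))\,d\nu_m(z)\Big|\lesssim|\xi|_+^{-4}.$$

*Proof.* Fourier inversion gives $\hat\mu_m(y)=\int_F\hat\mu(y+\eta1)\psi(-\eta m)\,d\eta$. For $y=0$, Lemma 1 gives the first assertion.

Let $y=\xi z'$ with $|\xi|>1$. The distance from $y$ to the line $F1$ is $|\xi|$. From
$$(y+\eta1)^\#=y^\#+\eta\big((\operatorname{tr}y)1-y\big)+\eta^21$$
we obtain $\|(y+\eta1)^\#-(y+\eta'1)^\#\|\ge|\eta-\eta'||\xi|$. So the maximum in Lemma 1, taken at $y+\eta1$, is always at least $|\xi|$. It is at most $q^i|\xi|$ only on a set of $\eta$ of measure at most $q^i$. Thus $|\hat\mu_m(y)|\le|\xi|^{-4}\sum_{i\ge0}q^{-3i}$. ∎

It follows that $\mathcal C_m$ consists of $q^{16}(1+O(q^{-3}))$ residue discs of equal mass.

**Lemma 3.** *Let $m,m'\in\{1,\varpi\}$, with $m=m'=1$ if $q$ is even. Let $z'\in\mathcal C_{m'}$ and $r\ge1$, and put $\psi_\xi(z)=\psi(\xi(z,z'))$. There is an orthogonal projection $P$ on $L^2(\nu_m)$, fixing all functions of $z$ modulo $\varpi^r$, such that for all $\xi,\xi'\in F$*
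$$|\langle P\psi_\xi,P\psi_{\xi'}\rangle|\lesssim\Delta^{-4},\qquad\Delta=\max\big(|\varpi^r\xi|_+|\varpi^r\xi'|_+,\ |\xi-\xi'|\big).$$

*Proof.* Put $e=|\varpi^r\xi|_+$ and $e'=|\varpi^r\xi'|_+$, and assume $e\ge e'$.

We begin with model cases. Let $t$ be a function on $(\varpi\mathcal O)^d$, with probability measure, and let $P$ be averaging over classes modulo $\varpi^r$. Put $I(t)=|\langle P\psi(\xi t),P\psi(\xi't)\rangle|$. This quantity is unchanged by adding constants and by isometric changes of variable. It is multiplicative for sums of functions of separate variables. If $t$ is a coordinate, then $I(t)=0$ unless $e=1$ and $\Delta\le q$.

If $t$ is a quadratic form with unimodular bilinear form, then
$$I(t)\le q^d\Delta^{-d/2}.\tag{8}$$
To prove this, recall that for a linear form $l$ the mean of $\psi(at+l)$ on $\mathcal O^d$ has modulus $|a|_+^{-d/2}$ if $\|l\|\le|a|_+$, and is zero otherwise. There are three ranges.

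* If $e=1$, then $P$ fixes both functions, and $I(t)=q^d\max(q^2,|\xi-\xi'|)^{-d/2}$.
* If $1<e\le q^r$, then $P\psi(\xi t)$ is the restriction of $\psi(\xi t)$ to the ball of radius $1/e$ about $0$. So $I(t)=q^d\max(e^2,|\xi-\xi'|)^{-d/2}$.
* If $e>q^r$, then $P\psi(\xi t)$ is supported on the ball of radius $q^{-r}$ and has modulus $(e/q^r)^{-d/2}$ there. So $I(t)\le q^d\max(eq^r,ee')^{-d/2}$, and $|\xi-\xi'|\le eq^r$.

Each case gives (8).

Now take $t(z)=(z,z')$ on $\mathcal C_m$. We let $P$ be averaging modulo $\varpi^r$, except on the discs in case (c) below. If $e=1$, then $P$ fixes both functions and Lemma 2 applies. So let $e>1$. Only the residue discs on which $dt\equiv0$ then contribute.

Use $\mathcal M$ to arrange that $t=z_{11}$. The trace becomes a linear form $\lambda(z)=(z,y)$ with $y\in\Lambda$. The polynomial $\det(e_1-\eta y)$ is a unit times $\eta^2(m'-\eta)$. Hence $\det y$ is a unit, $y^\flat\not\equiv0$, and $|\det y^\flat|=|m'|$.

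Diagonalize $y^\flat$, and then add multiples of rows $2$ and $3$ of $y$ to row $1$. This does not change $t$. With Hensel's lemma in the second case, it brings $\lambda$ to one of the forms
$$\begin{aligned}\lambda&=y_1z_{11}+y_2z_{22}+y_3z_{33}&&(m'=1),\\ \lambda&=n(y_0,z_{12})+\varpi y_2z_{22}+y_3z_{33}&&(m'=\varpi),\end{aligned}$$
where $y_1,y_2,y_3$ and $n(y_0)$ are units.

At a critical residue class, some $e_1-\eta y$ is conormal to the cone. By (7), either $\eta\equiv0$, or $m=m'=1$ and $z\equiv y_1^{-1}e_1$. If $\eta\equiv0$, then scaling and (6) show that the first row of $z$ vanishes modulo $\varpi$. The number of classes of this kind is $q^8+O(q^5)$, because they are the nonzero solutions of $\det z^\flat=0$ and one linear equation in ten variables. We distinguish three cases.

(a) *The class of $y_1^{-1}e_1$.* With $a=z_{12}/z_{11}$ and $b=z_{13}/z_{11}$ we have
$$t-y_1^{-1}=-y_1^{-1}t\,\big(y_2n(a)+y_3n(b)\big).$$
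The unit factors can be absorbed into half of the hyperbolic coordinates, by an isometric change of variable. So (8) gives $I\le\min(1,q^{16}\Delta^{-8})\le q^8\Delta^{-4}$.

(b) *The first row vanishes, and $\lambda$ is a submersion on the cone $\det z^\flat=0$, both modulo $\varpi$.* Operations on the indices $2,3$ make $z_{22}$ a unit. Solve $\lambda=m$ for one of the nine coordinates $z_{22},z_{23}$. Then $t=n(z_{12})/z_{22}$, and the unit factor is absorbed as before. So $I\le q^8\Delta^{-4}$.

(c) *The remaining classes.* Here the adjugate of $z^\flat$ is proportional to $y^\flat$ modulo $\varpi$. This forces $m=m'=\varpi$ and $z\equiv z_{22}e_2$. There are $q-1$ such classes, and $q$ is odd.

Put $\beta=z_{22}$ and $c=z_{23}$, and let $u$ be the component of $z_{12}$ orthogonal to $y_0$. The equation $\lambda=\varpi$ determines the other component, and
$$t=\frac{n(u)}{\beta}+\varpi^2g_c(\beta),\qquad g_c(\beta)=\frac{\big(1-y_2\beta-y_3n(c)/(\varpi\beta)\big)^2}{4n(y_0)\beta}.$$
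On these discs let $P$ average only in $u$ and $\beta$, with $c$ fixed. On the disc $\beta\equiv\beta_0$, multiplying $u$ by $(\beta_0/\beta)^{1/2}$ separates the variables. By (8), the first term contributes a factor at most $q^7\Delta^{-7/2}$.

Since $n(c)\in\varpi^2\mathcal O$, the reduction of $g_c$ is a nonzero multiple of $(1-y_2\beta)^2/\beta$. Its second derivative never vanishes. So on each disc $g_c$ is, up to an isometry and a constant, either a coordinate or a unit times a square. The factor $\varpi^2$ reduces $\Delta$ by at most a factor $q^4$. The second term therefore contributes at most $q^3\Delta^{-1/2}$, and $I\le q^{10}\Delta^{-4}$.

Each disc has mass $\lesssim q^{-16}$. Summing the three cases gives the lemma. ∎

We record three further local facts.

First, the full cone of rank one elements carries a measure invariant under the group preserving $\det$. It is given by $|z_{11}|^{-5}dz_{11}\,dz_{12}\,dz_{13}$ and is homogeneous of degree $12$. Normalize it to restrict to $\mu$, and let $dx$ be its fibre measure on $X(F)$. Then $dx$ is $G(F)$-invariant. By homogeneity, the disjoint sets $m^{-1}\mathcal C_m\subset X(F)$ have volumes
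$$|m|^{-11}\mu_m(\mathcal C_m).\tag{9}$$

Second, the computation for $m=m'=1$ is valid over any algebraically closed field. The critical points of $x\mapsto(x,y)$ on $X$ are $x=y$, with Hessian of rank $16$, and the $x$ orthogonal to $y$, with Hessian of rank $8$.

Third, $G(F)$ is transitive on $X(F)$ and on $Z(F)$. So the normal forms (a) and (b) hold near every critical point. For $\Phi\in C_c^\infty(X(F)^2)$ it follows that
$$\lim_{|\xi|\to\infty}|\xi|^4\iint\Phi(x,y)\,\psi(\xi(x,y))\,dx\,dy=\int_{Z(F)}\Phi\,d\zeta\tag{10}$$
for a nonzero invariant measure $\zeta$. The count of discs in (b) shows that the integral points of $Z$ have mass $1+O(q^{-3})$.

**Proof of Theorem 2.** Give $G(\mathbb A)$, $X(\mathbb A)$, $Z(\mathbb A)$ and $V_t(\mathbb A)$ their Tamagawa measures. After rescaling at infinity, the finite factors for $X$ and $Z$ are the measures $dx$ and $\zeta$ above. Let $\psi$ now be the standard character of $\mathbb A/k$.

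Choose $U_f\subset U$ meeting the spectrum of $L^2(X(k\otimes\mathbb R))$, and choose $\phi\in C_c^\infty(X(k\otimes\mathbb R))$ with $Q_f(\phi)=1$. Put $N=\mathrm N\mathfrak n$ and $D=\epsilon N$, where $0<\epsilon<1$ is fixed later. Implied constants do not depend on $\mathfrak n$ or $\epsilon$.

*The test space.* Let $\mathfrak m$ be a squarefree ideal prime to $2$, of norm at most $D$, with local generators $m_v\in\{1,\varpi_v\}$. Let $W_{\mathfrak m}$ be the space of functions on $X(\mathbb A_f)$ that are supported on $\prod_vm_v^{-1}\mathcal C_{m_v}$ and depend there only on the $m_vx_v$ modulo $\mathfrak n$.

These spaces are mutually orthogonal, and each has dimension $\gg N^{16}$. For large $D$ their sum $W$ satisfies
$$\dim W\gg DN^{16}.\tag{11}$$
For $w\in W$ put
$$\Theta w(g)=\sum_{x\in X(k)}(\phi\otimes w)(g^{-1}x),\qquad g\in G(k)\backslash G(\mathbb A).$$
By strong approximation this is a function on $\Gamma(\mathfrak n)\backslash G_\infty$. In view of (1), it suffices to show that the Hermitian form
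$$B(w,w')=\langle(R(f)-1)\Theta w,\Theta w'\rangle$$
has $\gg N^{17}$ positive eigenvalues.

*The inner product.* Put $\Phi=((f\cdot\phi-\phi)\otimes w)\otimes\overline{(\phi\otimes w')}$, a function on $X(\mathbb A)^2$. We claim that
$$B(w,w')=\langle w,w'\rangle+\int_{Z(\mathbb A)}\Phi+\sum_{\xi\in k}B_\xi(w,w'),\qquad B_\xi(w,w')=\iint\Phi(x,y)\,\psi(\xi(x,y))\,dx\,dy .\tag{12}$$

At a place where $G$ is compact, $J$ is Euclidean. There $(x,y)\in[0,1]$, with value $1$ only for $x=y$ and value $0$ only for orthogonal pairs. So $X(k)^2$ is the disjoint union of the diagonal, $Z(k)$ and the sets $V_t(k)$.

If $V_t$ has adelic points, then it has rational points. To see this, move the first coordinate to a rational point, which is possible by the statements on $H^1$, and apply the Hasse–Minkowski theorem to the fibre.

For each of these varieties, the statements on $H^1$ and Lang's theorem give a bijection between rational and adelic orbits. All stabilizers have Tamagawa number $1$. Unfolding therefore gives
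$$B(w,w')=\langle w,w'\rangle+\int_{Z(\mathbb A)}\Phi+\sum_{t\ne0,1}\int_{V_t(\mathbb A)}\Phi .$$

By stationary phase and the ranks of the Hessians, the archimedean factor of $B_\xi$ is
$$O\Big(\prod_{v\mid\infty}\max(1,|\xi|_v)^{-4}\Big),\tag{13}$$
with normalized absolute values. Together with Lemmas 2 and 3, this bounds $B_\xi(w,w')$, for fixed $w,w'$ and all $\xi\in\mathbb A$, by a multiple of $\prod_v\max(1,|\xi_v|_v)^{-4}$. This bound is integrable on $\mathbb A$. It is also summable on $k$, since $O(T^2)$ elements of $k$ have height at most $T$.

Hence the image of $\Phi\,dx\,dy$ under the trace form has a continuous compactly supported density on $\mathbb A$, and Poisson summation applies to that density. Its value at a rational $t\ne0,1$ is $\int_{V_t(\mathbb A)}\Phi$. Its values at $0$ and $1$ vanish, by continuity at the compact place. This proves (12).

Write $B=\langle\ ,\ \rangle+B_0+E$. The form $B_0$ has rank at most one. We estimate the Hilbert–Schmidt norm of $E$ on a block $W_{\mathfrak m}\times W_{\mathfrak m'}$. Put $M=\mathrm N(\mathfrak m\mathfrak m')$.

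*The term from $Z$.* Let $v$ be a finite place, and let $r\ge0$ be the exponent of $\mathfrak n$ at $v$. By (9) and Lemmas 2 and 3, the double integral in (10) defines a local form of Hilbert–Schmidt norm
$$\lesssim|mm'|^{-11/2}\,|\varpi^r\xi/(mm')|_+^{-4}.$$
The limit (10) therefore has norm $\lesssim|mm'|^{-3/2}q^{4r}$. So the squared norm of the term from $Z$ is $O(M^3N^8)$.

*The terms $\xi\ne0$.* Let $a$ be an idele, equal to $1$ at infinity, whose finite part generates $\mathfrak d\mathfrak n(\mathfrak m\mathfrak m')^{-1}$, where $\mathfrak d$ is the different. Its norm $L$ satisfies $L\asymp M/N$ and $L\le N$. Define
$$h_v(\xi)=\max(1,|a_v\xi|_v),\qquad h=\prod_vh_v,\qquad s_v(\xi,\xi')=\frac{|a_v(\xi-\xi')|_v}{h_v(\xi)h_v(\xi')}.$$
At finite places $s_v$ is the chordal distance on the projective line, an ultrametric bounded by $1$. At infinite places it is bounded, and at real places it is comparable to the distance on a circle. The product formula gives
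$$h(\xi)\ge L\quad(\xi\ne0),\qquad\prod_vs_v(\xi,\xi')=\frac L{h(\xi)h(\xi')}\quad(\xi\ne\xi').\tag{14}$$

Integrate out the places not dividing $\mathfrak n$, using (9), (13) and Lemma 2. With respect to the probability measures $\nu$, the form $B_\xi$ then has kernel
$$c(\xi)\prod_{v\mid\mathfrak n}\psi_v\big(\xi(z_v,z_v')/(m_vm_v')\big),\qquad c(\xi)\ll M^{11/2}\prod_{v\nmid\mathfrak n}h_v(\xi)^{-4}.$$
Fix $z'$, and let $E_\xi$ be the result of applying the projections of Lemma 3 to this function of $z$. By Bessel's inequality, a bound for $\|\sum_\xi E_\xi\|$ that is uniform in $z'$ also bounds the Hilbert–Schmidt norm of $\sum_\xi B_\xi$.

Let $N_v$ be the norm of the $v$-part of $\mathfrak n$. Lemma 3 gives
$$|\langle E_\xi,E_{\xi'}\rangle|\ll M^{11}h(\xi)^{-4}h(\xi')^{-4}\,(\mathrm N\mathfrak r)^{-4},\tag{15}$$
where $\mathfrak r=\mathfrak r(\xi,\xi')$ is the divisor of $\mathfrak n$ whose $v$-part has norm $\max(1,N_vs_v(\xi,\xi'))$.

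For $T=2^iL$ with $i\ge0$, let $S_T$ be the set of $\xi\ne0$ with $T\le h(\xi)<2T$. By (14), its points are separated by $\gg L/T^2$ on the circle at a fixed real place. If $S_T$ is nonempty then $T^2/L\ge T>\frac12$, so
$$|S_T|\ll T^2/L .$$

Now fix $\xi$ and $\mathfrak r$. By the ultrametric inequality, any two elements $\xi'\in S_T$ with $\mathfrak r(\xi,\xi')=\mathfrak r$ satisfy $\prod_{v\mid\mathfrak n}s_v\le\mathrm N\mathfrak r/N$. By (14), they are separated by $\gg LN/(T^2\,\mathrm N\mathfrak r)$ at the real place. Their number is therefore $O(1+T^2\,\mathrm N\mathfrak r/(LN))$.

Summing (15) over $\xi'$, $\mathfrak r$ and $\xi$, and using $L\le N$, we obtain
$$\Big\|\sum_{\xi\in S_T}E_\xi\Big\|^2\ll M^{11}T^{-8}\,\frac{T^2}L\Big(1+\frac{T^2}{LN}\Big)\ll2^{-4i}M^{11}L^{-7}.$$
Summing the norms over $i$ shows that the terms $\xi\ne0$ together have squared Hilbert–Schmidt norm $O(M^{11}L^{-7})=O(M^4N^7)$.

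*Conclusion.* There are $O(D^2)$ blocks, and $M\le D^2$. Hence
$$\|E\|_{\rm HS}^2\ll D^{10}N^7+D^8N^8=\epsilon^{10}N^{17}+\epsilon^8N^{16}.$$
By (11), $\dim W\gg\epsilon N^{17}$. Fix $\epsilon$ so small that $\|E\|^2_{\rm HS}\le\frac12\dim W$ for all large $N$.

On the hyperplane $\int w=0$ the form $B_0$ vanishes and $E$ is Hermitian. There $E$ has at most $\|E\|^2_{\rm HS}$ eigenvalues less than or equal to $-1$. So $B$ has at least $\frac12\dim W-1\gg N^{17}$ positive eigenvalues. ∎

## References

[BLS] M. Burger, J.-S. Li and P. Sarnak, *Ramanujan duals and automorphic spectrum*, Bull. Amer. Math. Soc. 26 (1992), 253–257.

[BS] M. Burger and P. Sarnak, *Ramanujan duals II*, Invent. Math. 106 (1991).

[CM] M. Cossutta and S. Marshall, *Theta lifting and cohomology growth in $p$-adic towers*, arXiv:1106.2765.

[CU] L. Clozel and E. Ullmo, *Équidistribution des points de Hecke*, in Contributions to automorphic forms, geometry, and number theory, Johns Hopkins Univ. Press, 2004.

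[D] J. Dixmier, *$C^*$-algebras*, North-Holland, 1977.

[GW] D. de George and N. Wallach, *Limit formulas for multiplicities in $L^2(\Gamma\backslash G)$*, Ann. of Math. 107 (1978).

[I] J. Igusa, *A classification of spinors up to dimension twelve*, Amer. J. Math. 92 (1970).

[Ko] R. Kottwitz, *Tamagawa numbers*, Ann. of Math. 127 (1988).

[KS] E. Karasiewicz and G. Savin, *The dual pair $\mathrm{Aut}(C)\times F_4$ ($p$-adic case)*, arXiv:2312.02853.

[LMW] B. Liu, D. B. McReynolds and B. Wen, *Complex-hyperbolic cycles and Betti-number growth for cocompact lattices in $F_4^{-20}$*, arXiv:2612.49743.

[PR] V. Platonov and A. Rapinchuk, *Algebraic groups and number theory*, Academic Press, 1994.

[Sa] Y. Sakellaridis, *Functorial transfer between relative trace formulas in rank 1*, Duke Math. J. 170 (2021).

[Sh] Y. Shan, *The global exceptional theta correspondence for the dual pair $F_4\times\mathrm{PGL}_2$*, arXiv:2501.19101.

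[ST] D. Studenmund and B. Tshishiku, *Counting flat cycles in the homology of locally symmetric spaces*, arXiv:2206.11986.

[SV] T. Springer and F. Veldkamp, *Octonions, Jordan algebras and exceptional groups*, Springer, 2000.

[SX] P. Sarnak and X. Xue, *Bounds for multiplicities of automorphic representations*, Duke Math. J. 64 (1991).

[T] M. Tsuzuki, *Limit formulas of period integrals for a certain symmetric pair*, J. Funct. Anal. 255 (2008).

[W] A. Weil, *Sur la formule de Siegel dans la théorie des groupes classiques*, Acta Math. 113 (1965).

[X] X. Xue, *On the Betti numbers of a hyperbolic manifold*, Geom. Funct. Anal. 2 (1992).
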